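\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,geometry,algorithm,algpseudocode}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{lemma}{Lemma}
\numberwithin{lemma}{section}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{observation}[lemma]{Observation}
\newtheorem{fact}[lemma]{Fact}
\newcommand{\opt}{\mathsf{opt}}
\newcommand{\cost}{\mathsf{cost}}
\newcommand{\tw}{\mathbf{tw}}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cQ}{\mathcal{Q}}

\title{Bipartizing Planar and (Pseudo-)Disk Graphs:\\ An Efficient Approximation Scheme}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Disk graphs are the intersection graphs of disks in the plane, and they include all planar graphs and all unit-disk graphs.
\textsc{Bipartization}, or \textsc{Odd Cycle Transversal}, asks for a smallest set of vertices whose removal leaves a bipartite graph.
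Lokshtanov, Panolan, Saurabh, Xue and Zehavi gave a $(3-\alpha)$-approximation for this problem on disk graphs, for a small constant $\alpha>0$. Whether it has an approximation scheme has been open even on planar graphs and on unit-disk graphs.
We give a deterministic $(1+\eps)$-approximation algorithm on disk graphs that runs in $2^{\poly(1/\eps)}n^{O(1)}$ time, for every $\eps>0$.
The algorithm needs no geometric realization, and it also works on pseudo-disk graphs and map graphs.
\end{abstract}

\section{Introduction}

A \emph{disk graph} has one vertex for each member of a finite family of disks in $\mathbb{R}^2$, and one edge for each intersecting pair.
Unit-disk graphs are a special case, and so are planar graphs, by the circle packing theorem.
Many vertex-deletion problems, among them \textsc{Vertex Cover} and \textsc{Feedback Vertex Set}, have efficient polynomial-time approximation schemes (EPTASes) on disk graphs~\cite{LPSXZ23}.

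This paper concerns a prominent exception. In \textsc{Bipartization}, also called \textsc{Odd Cycle Transversal}, we must remove as few vertices as possible from a graph to make it bipartite.
The problem is NP-hard on planar graphs~\cite{CNR}.
The usual route to an approximation scheme relies on the graph having small treewidth once a solution is removed. That route is closed here, since grids are bipartite.

On general graphs, the Unique Games Conjecture excludes every constant approximation ratio~\cite{BK}.
On planar graphs, Goemans and Williamson~\cite{GW} gave a primal-dual $3$-approximation, and the best known ratio is $2.4$, due to Berman and Yaroslavtsev~\cite{BY} (see also~\cite{PS}).\footnote{The ratio $9/4$ from~\cite{GW} is often quoted, but its analysis was found to be flawed in~\cite{BY}. We use only the $3$-approximation.}
Triangle-free disk graphs are planar, so removing a maximal packing of triangles yields a folklore $3$-approximation on disk graphs.
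To our knowledge, the only improvement on it is the following.

\begin{theorem}[Lokshtanov, Panolan, Saurabh, Xue and Zehavi~\cite{LPSXZ24}]
For some constant $\alpha>0$, \textsc{Bipartization} has a polynomial-time $(3-\alpha)$-approximation on disk graphs and on pseudo-disk graphs.
\end{theorem}

Their randomized algorithm has ratio about $2.99993$.
They also point to the long-standing question of whether the problem has an approximation scheme on planar graphs or on unit-disk graphs.
Our main result answers both parts of this question.

\begin{theorem}\label{thm:main}
There is a deterministic algorithm that, given an $n$-vertex disk graph and $\eps\in(0,1)$, computes a $(1+\eps)$-approximate solution for \textsc{Bipartization} in $2^{\poly(1/\eps)}n^{O(1)}$ time.
In particular, the problem has an EPTAS on planar graphs and on unit-disk graphs.
\end{theorem}

The algorithm is \emph{robust}: its input is the graph alone, without the disks.
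It also covers the full range of~\cite{LPSXZ24}.

\begin{theorem}\label{thm:pseudo}
Theorem~\ref{thm:main} holds for pseudo-disk graphs, again without a geometric realization.
\end{theorem}

The dependence on $\eps$ is optimal up to the degree of the polynomial in the exponent, assuming the Exponential-Time Hypothesis (ETH).
Indeed, taking $\eps=1/(n+1)$ solves the problem exactly, and planar \textsc{Vertex Cover} reduces to it by placing a new triangle on each edge.
Hence ETH excludes running time $2^{o(1/\sqrt{\eps})}n^{O(1)}$; see~\cite[Chapter~14]{book}.

The proof has two parts.
First we remove some vertices, nearly all of which belong to an optimal solution. What remains becomes planar on contracting $O_\eps(\opt)$ groups of constant size, and is bipartite outside these groups.
Second, we describe a solution by an even subgraph of the vertex--face incidence graph of the contracted graph. This subgraph splits into paths between groups.
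Several paths may share a vertex and pay for it only once, and this is what makes the problem hard.
We show that the paths can be chosen so that the long ones gain little from sharing. They can then be moved into a light spanner, while the short ones stay close to the groups.
The resulting search space has bounded treewidth after a few cheap contractions.

\paragraph{Other related work.}
The link between planar bipartization and parity problems on faces goes back to Hadlock~\cite{Had} for edge deletion. For vertex deletion it is used in~\cite{FHRV,JPvL}.
Our second part follows Klein's framework of spanners and contractions~\cite{K06,K08}, together with the prize-collecting clustering of Bateni, Hajiaghayi and Marx~\cite{BHM}.
The closest uses of this framework that we know are the schemes for planar \textsc{Multiway Cut}~\cite{BHKM} and for \textsc{Steiner Tree} on map graphs~\cite{BLMSU}. The latter also deals with unit costs on vertices.
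In the first part, removing cliques is a standard step, used for $K_4$ in~\cite{LPSXZ24}, and our use of matchings in neighborhoods resembles the branching in~\cite{LPSXZ22}.
Recent quasipolynomial-time schemes for vertex deletion on induced-minor-free graphs~\cite{LPSXZ26} require a target class of bounded treewidth, so they do not apply to \textsc{Bipartization}.

\section{Preliminaries}

An \emph{odd cycle transversal} (OCT) of $G$ is a set $S\subseteq V(G)$ such that $G-S$ is bipartite, and $\opt(G)$ is the least size of an OCT.
We write $N_G(S)$ and $N_G[S]$ for the open and closed neighborhoods of $S$, and $\tw$ for treewidth.
Auxiliary graphs may have parallel edges.
A set of edges is \emph{even} if every vertex is incident with an even number of them.
For a family $\cC$ of disjoint nonempty vertex sets, $V(\cC)$ is their union. The graph $G/\cC$ is obtained by identifying each set to one vertex, deleting loops and keeping parallel edges.

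We need only one property of disk graphs.
Call $G$ \emph{supported} if it has a family $\cQ$ of cliques such that
\begin{itemize}
\item every edge of $G$ lies in a member of $\cQ$, and
\item for every $U\subseteq V(G)$ there is a planar graph $P_U$ on $U$ in which each nonempty set $Q\cap U$, $Q\in\cQ$, induces a connected subgraph.
\end{itemize}
Edges of $P_U$ that lie in no member of $\cQ$ can be dropped, so we assume $P_U\subseteq G[U]$.
Induced subgraphs of supported graphs are supported.
The objects $\cQ$ and $P_U$ appear only in the analysis.

A family of compact connected regions in the plane, each bounded by disjoint Jordan curves, is \emph{non-piercing} if $A\setminus B$ is connected for all members $A,B$.
As usual, the boundaries are in general position: they meet in finitely many points, and exactly two of them cross at each such point.

\begin{fact}[Raman and Ray~\cite{RR}]\label{f:support}
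For every finite non-piercing family and every finite set of points, there is a planar graph on the regions in which the regions containing any one of the points induce a connected subgraph.
\end{fact}

Given such a family, choose a point in each nonempty pairwise intersection, and let $\cQ$ consist of the cliques at these points. Fact~\ref{f:support}, applied to all subfamilies, shows that the intersection graph is supported.
Disks are non-piercing, and a slight enlargement puts them in general position without changing the graph. Thus \emph{disk graphs are supported}.

We use four results on planar graphs and one on general graphs. When edges have lengths, $\ell(\cdot)$ denotes total length.

\begin{fact}[Lipton and Tarjan~\cite{LT}]\label{f:sep}
There is a constant $\gamma\ge1$ such that, for all $s\ge1$, every $n$-vertex planar graph has a set of at most $\gamma n/\sqrt{s}$ vertices whose removal leaves components with at most $s$ vertices each.
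\end{fact}

\begin{fact}[Klein~\cite{K06}]\label{f:spanner}
Given a planar graph with nonnegative edge lengths, a tree $Z$ in it, and an integer $t\ge2$, one can compute in $\poly(n,t)$ time a subgraph of length at most $t^{O(1)}\ell(Z)$ that preserves all distances between vertices of $Z$ up to a factor $1+1/t$.
\end{fact}

\begin{fact}[Klein~\cite{K08}; see also~\cite{DHM}]\label{f:contract}
Given a planar graph with $m$ edges and an integer $q\ge1$, one can compute in polynomial time a set of at most $m/q$ edges whose contraction gives treewidth $O(q)$.
\end{fact}

\begin{fact}[Fomin, Golovach and Thilikos~\cite{FGT}; see~{\cite[Chapter~7]{book}}]\label{f:grid}
Every connected planar graph $P$ can be contracted, for some $s$ with $\tw(P)=O(s)$, to a supergraph of the $s\times s$ grid on $\{1,\dots,s\}^2$ in which every edge either changes each coordinate by at most one or joins two boundary vertices.
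\end{fact}

\begin{fact}[Bateni, Hajiaghayi and Marx~\cite{BHM}]\label{f:pc}
Given a graph with positive edge lengths, a vertex set $X$ and $\beta>0$, one can compute in polynomial time a spanning forest $Z$ (possibly with isolated vertices) such that $\ell(Z)\le2\beta|X|$ and the following holds.
For every subgraph $L$ there is a set $X_1\subseteq X$ with $|X_1|\le\ell(L)/\beta$ such that any two vertices of $X\setminus X_1$ connected in $L$ are also connected in $Z$.
\end{fact}

Fact~\ref{f:pc} is stated in~\cite{BHM} in terms of Steiner forests, so Appendix~\ref{app:pc} gives their argument in the form above.
The next lemma is a standard consequence of Fact~\ref{f:grid}; compare~\cite{BT}.

\begin{lemma}\label{lem:uncontract}
Let $r\ge1$. Partition the vertices of a planar graph $P$ into parts that induce connected subgraphs of radius at most $r$, and let $M$ be obtained by contracting the parts. Then $\tw(P)=O(r(\tw(M)+1))$.
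\end{lemma}
\begin{proof}
Assume that $P$ is connected and apply Fact~\ref{f:grid}.
In $\Lambda=\{2r+2,\dots,s-2r-1\}$ choose a set $I$ of at least $s/(2r+1)-2$ indices that pairwise differ by more than $2r$.
For $i\in I$, call the preimage in $P$ of $\{i\}\times\Lambda$ a row, and that of $\Lambda\times\{i\}$ a column. These sets are connected.
A walk of at most $2r$ edges starting in $\Lambda^2$ never reaches the boundary, so it changes each coordinate by at most $2r$.
Hence no part meets two rows or two columns.
In $M$, the images of the rows are therefore disjoint, as are those of the columns, and each row meets each column.
The unions of one row and one column form a bramble of order at least $|I|$. Thus $\tw(M)\ge|I|-1$.
\end{proof}

\section{Our algorithm}

A \emph{$c$-frame} of a graph $G$ is a family $\cC$ of disjoint nonempty vertex sets, called \emph{groups}, such that each group has at most $c$ vertices, $G-V(\cC)$ is bipartite, and $G/\cC$ is planar.
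Section~\ref{sec:pre} reduces the problem to graphs with a small frame, and the remaining sections solve it on such graphs.
For a planar input the reduction can be skipped, as the singletons of a $3$-approximate OCT form a $1$-frame.

\subsection{Preprocessing: reducing to graphs with a small frame}\label{sec:pre}

\begin{lemma}\label{lem:reduction}
Given a supported graph $G$ and $\eps\in(0,1)$, one can compute in $2^{\poly(1/\eps)}n^{O(1)}$ time a set $D\subseteq V(G)$, a $c$-frame $\cC$ of $G-D$, and $\delta\in(0,1)$, such that $c,1/\delta\le\poly(1/\eps)$ and
\[
|D|+\opt(G-D)+\delta|\cC|\le(1+\eps)\,\opt(G).
\]
\end{lemma}

We start with some simple properties. The proof of (ii) is the sampling argument of Clarkson and Shor~\cite{CS}.

\begin{lemma}\label{lem:sparse}
Let $G$ be an $n$-vertex supported graph, let $p\ge3$, and let $d=9p$.
\begin{enumerate}
\item[(i)] An OCT of size at most $3\,\opt(G)$ can be computed in polynomial time.
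\item[(ii)] If $G$ is $K_p$-free, then it has at most $dn$ edges and is $2d$-degenerate.
\item[(iii)] If $G$ is $K_p$-free, $A\subseteq V(G)$ and $\Delta\ge4d$, then at most $4d|A|/\Delta$ vertices have $\Delta$ or more neighbors in $A$.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) If $G[U]$ is triangle-free then $G[U]=P_U$, which is planar. So the folklore algorithm applies: take the vertices of a maximal triangle packing, and add a $3$-approximate OCT of the planar remainder~\cite{GW}.

(ii) Put each vertex into $U$ independently with probability $1/p$. For an edge $uv$, fix $Q\in\cQ$ containing it.
As $|Q|<p$, we have $Q\cap U=\{u,v\}$ with probability at least $p^{-2}(1-1/p)^{p-1}\ge1/(3p^2)$. In that case $uv$ is an edge of $P_U$.
Since $P_U$ has at most $3|U|$ edges, $|E(G)|/(3p^2)\le3n/p$. The same holds for all induced subgraphs.

(iii) If $B$ is the set of these vertices, then $\Delta|B|\le2|E(G[A\cup B])|\le2d|A|+\frac{\Delta}{2}|B|$.
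\end{proof}

We now prove Lemma~\ref{lem:reduction}. Fix an optimal OCT $S^*$ of $G$, write $\opt=|S^*|$, and set
\[
\eta=\frac{\eps}{5},\quad p=\Big\lceil\frac2\eta\Big\rceil+2,\quad d=9p,\quad
\mu=\Big\lceil\frac{4d}{\eta}\Big\rceil,\quad \Delta=\Big\lceil\frac{24d\mu}{\eta}\Big\rceil,\quad
\delta=\frac{\eta}{12d\mu},\quad c=\Big\lceil\Big(\frac{4\gamma\Delta^3}{\delta}\Big)^2\Big\rceil .
\]
We remove four sets $D_1,\dots,D_4$ in turn, each with $|D_i\setminus S^*|\le\eta\,\opt$. Let $G_i=G-(D_1\cup\dots\cup D_i)$.

\paragraph{Step 1: large cliques.}
Scan the vertices while maintaining a set $U$, initially empty, with $G[U]$ being $K_p$-free.
After the next vertex $v$ is added to $U$, the graph $G[U]$ is $(2d+1)$-degenerate, so its cliques can be listed in $2^{O(d)}n^{O(1)}$ time.
If there is a $K_p$, it contains $v$, and we move its vertices from $U$ to $D_1$.
At the end $G_1$ is $K_p$-free and $D_1$ is a disjoint union of $p$-cliques.
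The set $S^*$ misses at most two vertices of each, so $|D_1\setminus S^*|\le2\,\opt/(p-2)\le\eta\,\opt$.

\paragraph{Step 2: triangles.}
Compute an OCT $F$ of $G_1$ with $|F|\le3\,\opt$. For each $y\in F$, compute a maximal matching $M_y$ in the subgraph induced by $N_{G_1}(y)$.
Let $D_2=\{y\in F:|M_y|\ge\mu\}$.
If $y\in D_2\setminus S^*$, then $S^*$ meets every edge of $M_y$, so $y$ has at least $\mu$ neighbors in $S^*\cap V(G_1)$.
Lemma~\ref{lem:sparse}(iii) gives $|D_2\setminus S^*|\le\eta\,\opt$. Put
\[
Y_2=V(G_2)\cap\bigcup_{y\in F\setminus D_2}\big(\{y\}\cup V(M_y)\big).
\]
Then $|Y_2|\le6\mu\,\opt$, and $G_2-Y_2$ is bipartite.
A triangle of $G_2$ contains some $y\in F\setminus D_2$, and its opposite edge meets $V(M_y)$ by maximality. Hence
\begin{equation}\label{eq:two}
\text{every triangle of $G_2$ has at least two vertices in $Y_2$.}
\end{equation}

\paragraph{Step 3: high degrees.}
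Let $D_3$ consist of the vertices of $G_2$ with at least $\Delta$ neighbors in $Y_2$.
By Lemma~\ref{lem:sparse}(iii), $|D_3|\le4d|Y_2|/\Delta\le\eta\,\opt$. Put $Y_3=Y_2\setminus D_3$.

\paragraph{Step 4: forming the groups.}
For each edge $yy'$ of $G_3[Y_3]$ whose ends have a common neighbor in $V(G_3)\setminus Y_3$, choose one such neighbor and call it the \emph{witness} of $yy'$.
Let $\Gamma$ be obtained from $G_3[Y_3]$ by adding, for each such edge, its witness $w$ and the edges $wy,wy'$. A vertex may witness several edges.
Every edge of $\Gamma$ has an end in $Y_3$, the maximum degree of $\Gamma$ is at most $2\Delta$, and
\[
|V(\Gamma)|\le(d+1)|Y_3|\le12d\mu\,\opt=\eta\,\opt/\delta .
\]
We cut $\Gamma$ by the greedy method for bounded-degree graphs (see~\cite{HKNO}), taking care not to remove witnesses.

\begin{observation}\label{obs:cut}
In $2^{\poly(1/\eps)}n^{O(1)}$ time one can find $D_4\subseteq Y_3$ with $|D_4|\le\delta|V(\Gamma)|$ such that every component of $\Gamma-D_4$ has at most $c$ vertices.
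\end{observation}
\begin{proof}
We claim that each nonempty $U\subseteq V(\Gamma)$ contains a nonempty set $I$, connected in $\Gamma$, with $|I|\le c$ and $|N_\Gamma(I)\cap U|\le\delta|I|/\Delta$.
Apply Fact~\ref{f:sep} to $P_U$ with $s=c$ to get a set $B$, and let $B'=B\cup(U\cap Y_3\cap N_G(B))$.
By Step~3, $|B'|\le\Delta|B|\le\delta|U|/(4\Delta^2)$.
Consider an edge $yv$ of $\Gamma[U\setminus B']$, with $y\in Y_3$. A clique $Q\in\cQ$ containing it avoids $B$, since otherwise $y\in B'$.
So $y$ and $v$ lie in one component of $P_U-B$.
Thus the components of $\Gamma[U\setminus B']$ have at most $c$ vertices each.
Their sizes sum to at least $|U|/2$, and the sizes of their neighborhoods in $\Gamma[U]$ sum to at most $2\Delta|B'|\le\delta|U|/(2\Delta)$. One of them serves as $I$.

Start with $U=V(\Gamma)$ and $B_0=\emptyset$. While $U\ne\emptyset$, find such a set $I$ by trying all the at most $n(2\Delta)^{O(c)}$ connected sets of size at most $c$. Move $N_\Gamma(I)\cap U$ from $U$ to $B_0$, and remove $I$ from $U$.
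In the end $|B_0|\le\delta|V(\Gamma)|/\Delta$, and the components of $\Gamma-B_0$ are the sets $I$.
Let $D_4=Y_3\cap N_\Gamma[B_0]$. Then $|D_4|\le\Delta|B_0|$, and every vertex of $B_0\setminus D_4$ is isolated in $\Gamma-D_4$.
\end{proof}

Let $\cC$ consist of the vertex sets of the components of $\Gamma-D_4$. Both $|D_4|$ and $\delta|\cC|$ are at most $\eta\,\opt$.

\begin{observation}\label{obs:frame}
$\cC$ is a $c$-frame of $G_4$.
\end{observation}
\begin{proof}
Let $Y=Y_3\setminus D_4=Y_2\cap V(G_4)$. As $Y\subseteq V(\cC)$, the graph $G_4-V(\cC)$ is bipartite. It remains to prove planarity.
Let $P=P_{V(G_4)}$. For each edge $uv$ of $G_4$, choose $Q\in\cQ$ containing it and put $Q_{uv}=Q\cap V(G_4)$. This is a clique of $G_4$ that is connected in $P$.
Adjacent vertices of $Y$ lie in the same group. Together with~\eqref{eq:two}, this gives
\begin{equation}\label{eq:star}
\text{if $y\in Y$ is adjacent to $v\notin Y$, then $Q_{yv}\setminus\{v\}$ is contained in the group of $y$.}
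\end{equation}

We first show that each group $C$ is connected in $P$. It suffices to connect, within $P[C]$, the ends of each edge of $\Gamma[C]$.
For an edge $yw$ with $w$ a witness, $Q_{yw}\subseteq C$ by~\eqref{eq:star}.
If an edge $yy'$ inside $Y$ has a witness $w$, then $w\in C$ because $D_4\subseteq Y_3$, and we apply the previous case to $yw$ and $y'w$.
If it has no witness, then $Q_{yy'}\subseteq Y$, so $Q_{yy'}\subseteq C$.

Hence $P/\cC$ is planar. Now let $uv$ be an edge of $G_4$ that is not inside a group, so that $u$ and $v$ are not both in $Y$.
If neither is in $Y$, then $Q_{uv}=\{u,v\}$ by~\eqref{eq:two}, and $uv\in E(P)$.
If $u\in Y$, then $v$ has a $P$-neighbor in $Q_{uv}\setminus\{v\}$, which lies in the group of $u$ by~\eqref{eq:star}.
So every edge of $G_4/\cC$ has the same ends as some edge of $P/\cC$, and $G_4/\cC$ is planar.
\end{proof}

Let $D=D_1\cup\dots\cup D_4$. Since $S^*\setminus D$ is an OCT of $G-D$, we have $|D|+\opt(G-D)\le\opt+|D\setminus S^*|\le(1+4\eta)\opt$.
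Adding $\delta|\cC|\le\eta\,\opt$ completes the proof of Lemma~\ref{lem:reduction}.

\subsection{The main algorithm}

From now on $G$ is an arbitrary graph with a frame. Our goal is the following.

\begin{theorem}\label{thm:frame}
Given an $n$-vertex graph $G$, a $c$-frame $\cC$ of $G$, and $\delta\in(0,1)$, one can compute an OCT of size at most $\opt(G)+\delta|\cC|$ in $2^{\poly(c/\delta)}n^{O(1)}$ time.
\end{theorem}

Let $H=G/\cC$, with an arbitrary plane embedding, and let $k=|\cC|$. Note that $\opt(G)\le ck$.
Components of $H$ can be treated separately. A component without a group is bipartite, and a single vertex is handled by brute force. So assume that $H$ is connected, has an edge, and $k\ge1$.
Call the vertices of $H$ that come from groups \emph{terminals}, and let $X$ be their set. The other vertices are \emph{ordinary}.
For a terminal $v$, let $C_v$ be its group and $c_v=c$. For an ordinary $v$, let $C_v=\{v\}$ and $c_v=1$.

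\paragraph{Labelings.}
Regard each edge of $H$ also as an edge of $G$.
Fix a proper $2$-coloring of $G-V(\cC)$. Orient $E(H)$ so that ordinary vertices of color $0$ are sources and those of color $1$ are sinks; edges between terminals are oriented arbitrarily.
A labeling $g\colon E(H)\to\{0,1\}$ \emph{requests}, for each edge $e$, the color $g(e)$ for its tail in $G$ and the color $1-g(e)$ for its head in $G$.
Let $\cost_v(g)$ be the least number of vertices that must be deleted from $G[C_v]$ so that the rest has a proper $2$-coloring meeting all requests made of it.
Then $0\le\cost_v(g)\le c_v$. An ordinary vertex costs $0$ if $g$ is constant on its edges, and $1$ otherwise.
Put $\cost(g)=\sum_{v\in V(H)}\cost_v(g)$.

A labeling $g$ gives an OCT of size $\cost(g)$, since the colorings of the sets $C_v$ combine to a proper coloring.
Conversely, take an OCT $S$ and a proper $2$-coloring of $G-S$. Each edge can be labeled in agreement with its ends outside $S$, and the resulting labeling has cost at most $|S|$.
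Thus the minimum cost is $\opt(G)$.

\paragraph{Even sets.}
The \emph{radial graph} $R$ has a node for each vertex and each face of $H$. It has an edge for each \emph{corner}, that is, each angle between consecutive edges $e,e'$ around a vertex $v$. This edge joins $v$ to the face containing the angle.
The graph $R$ is plane, connected and bipartite. Its faces correspond to the edges of $H$, and the corner between $e$ and $e'$ borders the faces corresponding to $e$ and $e'$.

Let $\partial g$ be the set of corners whose two edges have different labels.
The even sets of a connected plane graph are exactly the cuts of its dual. So the sets $\partial g$ are exactly the even subsets of $E(R)$, and $\partial g$ determines $g$ up to complementation.
For $J=\partial g$, let $J(v)$ be the set of edges of $J$ at $v$.
It determines the labels around $v$ up to complementation, which does not affect $\cost_v$.
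We may therefore write $\cost_v(J)$ and $\cost(J)$, and we have shown the following.

\begin{observation}\label{obs:even}
The minimum cost of an even set $J\subseteq E(R)$ is $\opt(G)$, and each even set $J$ yields an OCT of size $\cost(J)$.
The value $\cost_v(J)\in[0,c_v]$ depends only on $J(v)$. For an ordinary vertex $v$, it is $0$ if $J(v)=\emptyset$ and $1$ otherwise.
\end{observation}

Give every edge of $R$ at $v\in V(H)$ the length $c_v/2$.
Algorithm~\ref{alg} restricts the search to a subgraph $R'$, pays in advance for the vertices on a small edge set $E_0$, and solves the remaining problem exactly.

\begin{algorithm}[h]
\caption{$\textsc{Bipartization}(G,\cC,\delta)$ \hfill $\cC$ is a $c$-frame of $G$}\label{alg}
\begin{algorithmic}[1]
\State $t\gets\lceil220c^2/\delta\rceil$ and $r\gets t^2$
\State $Z\gets$ the forest of Fact~\ref{f:pc} for $R$, $X$ and $\beta=ct$
\State $Z^+\gets$ the union of the subgraphs of Fact~\ref{f:spanner} for the trees of $Z$, with parameter $t$
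\State $A\gets X\cup\{\text{ends of edges of }Z^+\}$
\State $R'\gets$ the subgraph of $R$ induced by the nodes within $r$ edges of $A$
\State $E_0\gets$ the edge set of Lemma~\ref{lem:tw}, and $V_0\gets\{v\in V(H):v\text{ is an end of an edge of }E_0\}$
\State $J\gets$ an even subset of $E(R')$ minimizing $\sum_{v\in V(H)\setminus V_0}\cost_v(J)$ \Comment{Lemma~\ref{lem:dp}}
\State \textbf{return} the OCT given by $J$
\end{algorithmic}
\end{algorithm}

We have $\ell(Z)\le2ctk$ and $c\le t$, so $\ell(Z^+)\le t^{O(1)}k$. Every edge has length at least $1/2$, and therefore
\begin{equation}\label{eq:A}
|A|\le t^{O(1)}k .
\end{equation}

\subsection{Analysis}

We show that $R'$ contains a near-optimal even set, that a suitable $E_0$ exists, and that line~7 can be executed efficiently.

\subsubsection{The quality of $R'$}

\begin{lemma}\label{lem:structure}
There is an even set $J'\subseteq E(R')$ with $\cost(J')\le\opt(G)+\delta k/2$.
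\end{lemma}

Let $J^*$ be an even set of minimum cost, and put $m=2ck$.
At most $\opt(G)\le ck$ ordinary vertices are incident with $J^*$, so at most $m$ vertices of $H$ are incident with it.

Take a maximal forest in $J^*$ and delete the face nodes that are leaves. The resulting forest $L$ connects the same pairs of terminals as $J^*$.
Each edge of $L$ has exactly one end at a face node, and these nodes have degree at least two.
Hence $|E(L)|\le m+|E(L)|/2$. It follows that $|E(L)|\le2m$ and $\ell(L)\le cm$.
By Fact~\ref{f:pc}, there is a partition $X=X_0\cup X_1$ such that
\begin{equation}\label{eq:cluster}
|X_1|\le m/t,\qquad\text{and terminals of $X_0$ connected in $J^*$ lie in one tree of $Z$.}
\end{equation}

Repeatedly remove from $J^*$ the edges of a cycle that avoids $X_0$, counting two parallel edges as a cycle.
This leaves an even set $J_0\subseteq J^*$ with $J_0(x)=J^*(x)$ for all $x\in X_0$.
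In the graph formed by the edges of $J_0$, split each $x\in X_0$ into copies of degree one.
The result is a forest $\cF$. Its leaves are these copies, and all its internal nodes have even degree.

We decompose $\cF$ into paths as follows. Root each tree at a leaf.
Put $h(u)=0$ for each non-root leaf $u$. For an internal node $u$, choose a \emph{preferred} child $u'$ with $h(u')$ minimum, and put $h(u)=h(u')+1$.
A \emph{leg} starts with the edge from a root to its child, or from an internal node to a non-preferred child. It then descends through preferred children to a leaf.
The legs partition $E(\cF)$ and have three properties.
\begin{enumerate}
\item[(L1)] Each internal node lies in the interior of exactly one leg.
\item[(L2)] The interior nodes of a leg, read upwards, have $h$-values $1,2,3,\dots$.
\item[(L3)] Each leg starting at an internal node $u$ has at least $h(u)$ edges.
\end{enumerate}
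An internal node $u$ is the start of $\deg_\cF(u)-2$ legs, which is an even number. Join these legs in pairs, and call $u$ the \emph{apex} of the resulting paths.
Together with the legs that start at roots, these paths partition $E(\cF)$ into leaf-to-leaf paths.

Call such a path \emph{long} if one of its legs has more than $r$ edges, and \emph{short} otherwise.
Let $\lambda$ be the number of long paths.
Let $\sigma$ be the number of pairs $(\pi,u)$ in which $\pi$ is a long path and $u\in V(H)$ is a node of $\pi$ with $\deg_\cF(u)\ge4$.
The next observation says that long paths share few vertices with other paths.

\begin{observation}\label{obs:share}
$\lambda\le4m/t^2$ and $\sigma\le16m/t$.
\end{observation}
\begin{proof}
Every second node of a leg is a vertex of $H$. So for $j\ge2$, a leg with more than $j$ edges has at least $\lfloor j/2\rfloor\ge j/4$ vertices of $H$ in its interior.
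By (L1), there are at most $4m/j$ such legs. Taking $j=r$ bounds $\lambda$.

Now consider the pairs $(\pi,u)$. There are at most $\lambda$ pairs in which $u$ is the apex of $\pi$. In all other pairs, $u$ is interior to a leg of $\pi$.
By (L2), at most $2t\lambda$ of these have $h(u)\le t$.
Suppose $h(u)>t$. Since $\deg_\cF(u)\ge4$, some leg starts at $u$, and it has more than $t$ edges by (L3).
There are at most $4m/t$ such legs, and by (L1) each $u$ occurs in only one pair of this kind.
Altogether $\sigma\le3t\lambda+4m/t\le16m/t$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:structure}]
In $R$, a long path $\pi$ is either a path between two terminals $x,x'\in X_0$ or a cycle through a terminal $x=x'\in X_0$.
By~\eqref{eq:cluster} and Fact~\ref{f:spanner}, there is an $x$--$x'$ path $\pi'$ with edges in $Z^+$ and $\ell(\pi')\le(1+1/t)\ell(\pi)$. If $x=x'$, we let $\pi'$ be the single node $x$.
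Let $J'$ be the symmetric difference of $J_0$ and all the sets $E(\pi)\mathbin{\triangle}E(\pi')$ for long $\pi$.
Then $J'$ is even, and each of its edges lies in $Z^+$ or on a short path.
Every node of a short path is within $r$ edges of $X$, so $J'\subseteq E(R')$.

Let $T$ be the set of vertices of $H$ on the paths $\pi'$, including their ends.
Let $S$ be the set of ordinary vertices that lie on a long path and have degree two in $\cF$. Each vertex of $S$ costs $1$ in $J^*$.
Consider a vertex $v\in V(H)\setminus(T\cup X_1)$.
If $v\in X_0$, then $J'(v)=J^*(v)$.
If $v$ is ordinary, then $J'(v)\subseteq J^*(v)$, and $J'(v)=\emptyset$ when $v\in S$.
Every vertex $v\in T\cup X_1$ costs at most $c_v$ in $J'$. By Observation~\ref{obs:even},
\[
\cost(J')\le\cost(J^*)-|S|+c|X_1|+\sum_{v\in T}c_v .
\]

By the choice of lengths, the values $c_v$ along $\pi'$ sum to $\ell(\pi')+c$.
Likewise, $\ell(\pi)$ equals $c$ plus the sum of $c_v$ over the internal nodes $v\in V(H)$ of $\pi$.
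Such a node either has degree two in $\cF$, in which case it lies in $S\cup X_1$ and on no other path, or is counted in $\sigma$. Hence
\[
\sum_{v\in T}c_v\le c\lambda+\Big(1+\frac1t\Big)\sum_{\pi\text{ long}}\ell(\pi)
\qquad\text{and}\qquad
\sum_{\pi\text{ long}}\ell(\pi)\le|S|+c\,(\lambda+|X_1|+\sigma).
\]
We combine these bounds with $|S|\le m$, \eqref{eq:cluster}, and Observation~\ref{obs:share}, noting that $\lambda\le m/t$:
\[
\cost(J')-\opt(G)\le\frac{|S|}{t}+3c\,(\lambda+|X_1|+\sigma)\le\frac{55cm}{t}=\frac{110c^2k}{t}\le\frac{\delta k}{2}.\qedhere
\]
\end{proof}

\subsubsection{The treewidth of $R'/E_0$}

The size of $R'$ is not bounded in terms of $k$, so Fact~\ref{f:contract} is too weak if applied to $R'$ itself.
We instead use that all of $R'$ is close to the small set $A$.

\begin{lemma}\label{lem:tw}
One can compute in polynomial time a set $E_0\subseteq E(R')$, incident with at most $\delta k/(2c)$ nodes, such that $\tw(R'/E_0)\le t^{O(1)}$.
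\end{lemma}
\begin{proof}
A breadth-first search from $A$ partitions $V(R')$ into \emph{cells}, one for each $a\in A$, such that the cell of $a$ is spanned by a tree of depth at most $r$ rooted at $a$.
Contract the cells and simplify. This gives a planar graph $M$ on $A$ with at most $3|A|$ edges.
Let $q=\lceil12(r+1)c|A|/(\delta k)\rceil$, which is at most $t^{O(1)}$ by~\eqref{eq:A}.
Fact~\ref{f:contract} gives $E_1\subseteq E(M)$ with $|E_1|\le3|A|/q$ and $\tw(M/E_1)=O(q)$.

For each $aa'\in E_1$, choose an $a$--$a'$ path with at most $2r+2$ nodes inside the cells of $a$ and $a'$. Let $E_0$ be the set of edges of these paths.
It is incident with at most $6(r+1)|A|/q\le\delta k/(2c)$ nodes.

For each component of the graph $(A,E_1)$, take the union of its cells. Every edge of $E_0$ lies inside one of these unions.
In $R'/E_0$ the roots within a union are merged into one node, so the union induces a connected subgraph of radius at most $r$.
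Contracting the unions gives $M/E_1$, up to loops and parallel edges. By Lemma~\ref{lem:uncontract}, $\tw(R'/E_0)=O(rq)$.
\end{proof}

\subsubsection{The dynamic program}

\begin{lemma}\label{lem:dp}
Line~7 of Algorithm~\ref{alg} can be executed in $2^{\poly(t)}n^{O(1)}$ time.
\end{lemma}
\begin{proof}
Let $R''$ be $R'/E_0$ with loops deleted and parallel edges kept.
An even set of $R'$ restricts to an even set of $R''$.
Conversely, let $J''$ be even in $R''$, and view it in $R'$. Each component of $E_0$ contains an even number of nodes of odd $J''$-degree, so $J''$ can be made even in $R'$ by adding edges of $E_0$.
Neither operation changes the edges at a vertex of $V(H)\setminus V_0$, and vertices outside $R'$ are ordinary and cost nothing.
It therefore suffices to optimize over the even sets of $R''$.

The cost of a terminal depends on the cyclic order of its corners, so we make this order part of the graph.
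Subdivide each edge $a$ of $R''$ with a node $z_a$.
Each terminal $x\notin V_0$ has all its corners in $R''$, in their original cyclic order. Join the nodes $z_a$ of consecutive corners of $x$.
The resulting graph $\widehat R$ is planar.
We recover $R''$ by contracting each $z_a$ into an end of $a$, namely into $x$ when $a$ is a corner of a terminal $x\notin V_0$.
These parts have radius at most one, so Lemmas~\ref{lem:uncontract} and~\ref{lem:tw} give $\tw(\widehat R)\le t^{O(1)}$.

We assign states to the nodes of $\widehat R$ as follows.
\begin{itemize}
\item Each $z_a$ holds a bit that says whether $a$ is chosen. The bits around each node of $R''$ must have an even sum.
\item Each ordinary vertex $v\notin V_0$ of $R''$ holds its cost, $0$ or $1$. The cost must be $1$ if an edge at $v$ is chosen.
\item Each terminal $x\notin V_0$ holds a subset of $C_x$ to be deleted and a proper $2$-coloring of the rest of $G[C_x]$. It pays the size of the subset.
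\item If $a$ is a corner of a terminal $x\notin V_0$, then $z_a$ also holds a label for the edge of $H$ that follows $a$ clockwise. This label must equal the label held at the preceding corner plus the bit of $z_a$, modulo $2$. Its request at $x$ must be met by the state of $x$, unless the vertex concerned is deleted.
\end{itemize}
For a fixed even set, the admissible labels around $x$ are the two complementary labelings that the set determines. So the least total payment is exactly the objective of line~7.

Each node has at most $4\cdot3^c$ states. Apart from the parity conditions, every constraint concerns one node or two adjacent nodes.
Compute a tree decomposition of $\widehat R$ of width $w=O(\tw(\widehat R))$ in polynomial time~\cite{ST}, and run the usual dynamic program.
For each node in a bag, it records the state and the parity of the bits of the neighbors already forgotten. The parity condition of a node is checked when the node is forgotten.
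This takes $3^{O(cw)}n^{O(1)}$ time.
\end{proof}

\subsubsection{Putting everything together}

\begin{proof}[Proof of Theorem~\ref{thm:frame}]
Let $J$ be the set found in line~7, and let $J'$ be the set of Lemma~\ref{lem:structure}.
By the choice of $J$ and Lemma~\ref{lem:tw},
\[
\cost(J)\le c|V_0|+\sum_{v\in V(H)\setminus V_0}\cost_v(J)\le\frac{\delta k}{2}+\cost(J')\le\opt(G)+\delta k .
\]
Observation~\ref{obs:even} turns $J$ into an OCT of this size. The running time is $2^{\poly(t)}n^{O(1)}$, and $t=O(c^2/\delta)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Disk graphs are supported, so Lemma~\ref{lem:reduction} provides $D$, $\cC$ and $\delta$.
Apply Theorem~\ref{thm:frame} to $G-D$, and add $D$ to its output.
This gives an OCT of $G$ of size at most $|D|+\opt(G-D)+\delta|\cC|\le(1+\eps)\opt(G)$, in $2^{\poly(1/\eps)}n^{O(1)}$ time.
\end{proof}

\section{Generalizations}

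The proof used nothing about the input except that it is supported. We have therefore proved a more general statement.

\begin{theorem}\label{thm:general}
\textsc{Bipartization} has a deterministic $(1+\eps)$-approximation algorithm running in $2^{\poly(1/\eps)}n^{O(1)}$ time on supported graphs. Only the graph is needed as input.
\end{theorem}

By Fact~\ref{f:support}, this covers the intersection graphs of non-piercing regions, which may have holes.
\emph{Pseudo-disks} are topological disks, in general position, whose boundaries pairwise meet at most twice. They are non-piercing, so Theorem~\ref{thm:pseudo} follows.

Theorem~\ref{thm:general} also covers \emph{map graphs}.
Such a graph arises from a planar bipartite graph $B$ with sides $V$ and $W$ by joining two vertices of $V$ when they have a common neighbor.
Take $\cQ=\{N_B(w):w\in W\}$. Given $U\subseteq V$, delete $V\setminus U$ from $B$, and contract each $w\in W$ into one of its remaining neighbors, or delete $w$ if it has none. The result is a valid choice of $P_U$.

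Our arguments use unit vertex costs and a planar embedding of $G/\cC$. We leave open whether approximation schemes exist for the vertex-weighted problem on planar graphs, and for the unweighted problem on all minor-free classes.

\appendix
\section{Prize-collecting clustering}\label{app:pc}

We prove Fact~\ref{f:pc}, following~\cite{BHM}.

Give each $x\in X$ the budget $\beta$. Start with singleton clusters and a forest with no edges.
A cluster is \emph{active} if it contains a vertex with unspent budget.
Each active cluster $S$ raises a variable $y_S$ at unit rate, and its first vertex with unspent budget pays for the increase. Let $y_{S,x}$ be the amount paid by $x$ towards $y_S$.
When an edge $e$ between two clusters satisfies $\sum_{S:\,e\text{ leaves }S}y_S=\ell(e)$, add $e$ to the forest and merge the two clusters.
Stop when all budgets are spent. There are $O(n)$ events, and throughout we have $\sum_{S:\,e\text{ leaves }S}y_S\le\ell(e)$ for every edge $e$.

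Call a set \emph{dead} if it was an inactive cluster at some time. While some dead set has exactly one forest edge leaving it, delete that edge. Let $Z$ be the final forest.

Fix a moment of the growth phase, and contract in $Z$ the clusters of that moment. The result is a forest in which no inactive cluster has degree one.
So the active clusters have average degree at most two. Integrating over time gives
\[
\ell(Z)=\sum_S y_S\cdot|\{e\in E(Z):e\text{ leaves }S\}|\le2\sum_Sy_S=2\beta|X| .
\]

Given $L$, let $X_1$ consist of those $x\in X$ for which every set $S$ with $y_{S,x}>0$ is left by an edge of $L$.
Then $\beta|X_1|$ is at most the sum of $y_S$ over the sets left by $L$, and this sum is at most $\ell(L)$.

Suppose that $x,x'\in X$ are connected in $L$ but not in $Z$. We claim that some dead set $S$ contains exactly one of them.
If they ended in different clusters, take one of those clusters.
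Otherwise, consider the first edge deleted from the forest path between them. The dead set responsible for this deletion is left by exactly one edge of the path, so it separates $x$ from $x'$.

Say $x\in S$. The budget of $x$ was already spent when $S$ was an inactive cluster. Hence every set $S'$ with $y_{S',x}>0$ satisfies $x\in S'\subseteq S$.
The $x$--$x'$ path in $L$ leaves all these sets, so $x\in X_1$. \qed

\end{document}
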